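# Counting Abstraction for the Images of Word Maps on Simple Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the set $w(G)$ of values of a group word $w$ in a finite simple group $G$ that is alternating of degree $r$ or of Lie type of rank $r$. We evaluate $w$ by moving a pebble through a network of replicated components, and give a counting abstraction of such networks that is exact. It follows that, if $w$ is not a proper power and $r$ is large, then $w$ misses at most $|G|^{1-c}$ elements of $G$, where $c=c(w)>0$. In alternating groups it misses only elements of bounded order. We deduce Shalev's conjecture that $|w(G)|\ge c(w)|G|/r$ for every non-trivial word.

## 1 Introduction

A word $w$ of a free group can be evaluated in any group $G$, by substituting elements for its letters. Describing the set $w(G)$ of its values amounts to deciding for which $g$ the equation $w=g$ is solvable. For finite simple groups, the best known instance is Ore's conjecture, now a theorem [10], that every element is a commutator.

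Two conjectures of Shalev predict what happens for arbitrary words (see also the survey [1]). Let $G$ be alternating of degree $r$, or simple of Lie type of rank $r$.

- The *size conjecture* [17] states that $|w(G)|\ge c(w)|G|/r$ for every $w\neq1$. Power words show that the exponent of $r$ cannot be improved.
- The *surjectivity conjecture* [16] states that $w(G)=G$, if $w\ne1$ is not a proper power and $r$ is large in terms of $w$.

The usual way to find values of an arbitrary word is to evaluate it in subgroups, such as products of groups $\mathrm{SL}_2$, where algebraic geometry applies. In large rank these subgroups meet few conjugacy classes. The resulting lower bounds on $|w(G)|/|G|$ tend to zero, even when $w$ is not a power.

**Contributions.** We prove the size conjecture (Theorem 5). It follows from a more precise result: if $w=u^d$ and $u$ is not a proper power, then in large rank $w(G)$ consists of all $d$-th powers, with at most $|G|^{1-c}$ exceptions (Theorem 4). For $d=1$, the density of the image therefore tends to $1$, uniformly in the field.

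The values are described explicitly. A non-power word takes as a value every element whose eigenspaces have dimension at most a small fraction of the whole (Theorem 2). This includes all regular elements of $\mathrm{SL}_n(K)$, for large $n$ and any field $K$. In alternating groups, it takes every value of large enough order (Theorem 3). We do not prove the surjectivity conjecture for the remaining elements.

The method resembles, and takes its terminology from, two ideas of Bozga, Iosif, Sangnier and Villani [3], introduced for the verification of parameterized networks. The first is to fold all replicas of a component into one and remember only their number. The second is to judge a sequence of pebble moves by its net effect, or *footprint*, and to discard sequences whose footprint is null. In our networks the pebble follows the letters of $w$, and footprints lie in a non-commutative group acting on the replicas. We design components in which all footprints but one cancel, so that only certain counts matter. No theorem of [3] is needed.

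**Related Work.** Larsen [7] proved $|w(G)|\ge|G|^{1-o(1)}$, and the size conjecture in bounded rank. Larsen and Shalev [8] proved it for the Lie types other than linear and unitary, and obtained the density $n^{-29/9-o(1)}$ for $A_n$. For linear and unitary groups, Nikolov and Pyber [11] gave a density that is exponentially small in the rank. To our knowledge, these are the best earlier bounds for arbitrary words. Density tending to $1$ was known for special words, see e.g. [4]. It is also known that $w(G)^2=G$ for large $G$ [9], and that non-power words can fail to be surjective in bounded rank [6].

The closest work in method is that of Schneider and Thom [15]. They use monomial matrices and cohomology to show that, in large rank, every element is *close* to a value of $w$ in the normalized Hamming or rank metric. Here the equation is solved exactly.

Our networks are Stallings graphs [18], and twisting their edges is a voltage construction [5]. The switch of Section 3.1 is inspired by crossing walls in small cancellation complexes [21] and by Barrington's use of commutators [2]. Lemma 3 follows the absorption method [14]. Lemma 6 is a Rokhlin lemma, proved with several scales in the manner of Ornstein and Weiss [13].

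## 2 Preliminaries

Permutations and linear maps act on the right. The set $w(G)$ is invariant under automorphisms of $G$. It does not change if we conjugate $w$ or replace a generator by its inverse.

### 2.1 Spaces

We treat three kinds of *spaces* $V$ together. Each has a symmetry group $I(V)$, a sum $\oplus$ and a *standard fibre*.

| Kind | $V$ | $I(V)$ | Sum | Standard fibre |
|---|---|---|---|---|
| (S) | finite set | symmetric group | disjoint union | point |
| (L) | finite-dimensional vector space over any field $K$ | $\mathrm{GL}(V)$ | direct sum | line |
| (F) | formed space over a finite field $K$ | isometry group | orthogonal sum | hyperbolic plane |

A formed space carries a non-degenerate alternating or Hermitian form $\langle\cdot,\cdot\rangle$, or a quadratic form $Q$ with non-degenerate polar form $\langle\cdot,\cdot\rangle$. The dimension of a set is its cardinality.

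Let $G(V)$ be the derived subgroup of $I(V)$. In large dimension it is an alternating group, or one of $\mathrm{SL},\mathrm{Sp},\mathrm{SU},\Omega$. Every finite simple group of Lie type of large rank is the quotient of some $G(V)$ by its centre. We use the following facts, where $n_*$ is an absolute constant.

**Fact 1** [19]. *If $V=V_1\oplus V_2$ and $\dim V_1\ge n_*$, then an element of $I(V_1)$ is in $G(V_1)$ if and only if its extension by the identity is in $G(V)$.*

Indeed, these subgroups are defined by the sign, determinant, spinor norm or Dickson invariant.

**Fact 2** [12, 20, 10]. *If $\dim V\ge n_*$, every element of $G(V)$ is a commutator in $I(V)$.*

**Fact 3** [19]. *Witt's extension and cancellation theorems hold for formed spaces. A formed space is a sum of hyperbolic planes and an anisotropic part $U_0$, with $\dim U_0\le2$. The space $U_0^{\oplus4}$ is a sum of hyperbolic planes.*

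For a permutation $g$, let $\nu(g)$ be its number of cycles, including fixed points. For a linear map, let $\nu(g)$ be its number of invariant factors, which is the largest dimension of an eigenspace over the algebraic closure. In that case $\dim\ker f(g)\le\nu(g)\deg f$ for every non-zero polynomial $f$.

### 2.2 Networks

Until the end of Section 4, we fix a word $w\ne1$ that is not a proper power. We may assume that $w=w_0\cdots w_{m-1}$ is cyclically reduced, that every generator of the free group $F$ occurs in it, and that $w_0=x$ is a generator. The case $m=1$ is trivial, so let $m\ge2$. Indices of letters are taken modulo $m$.

A *network* is a directed graph with edges labeled by generators, in which each vertex has at most one outgoing and one incoming edge of each label. Networks are finite unless stated otherwise. For a letter $a=y^{\pm1}$, we write $va$ for the vertex reached from $v$ by following a $y$-edge forwards or backwards, respectively.

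If $va$ is undefined, then $(v,a)$ is a *free $a$-port*. *Linking* free ports $(u,y)$ and $(v,y^{-1})$ adds a $y$-edge from $u$ to $v$. A network without free ports is *closed*. It defines a permutation $\sigma_y$ of its vertices for each generator $y$, and we put $P=w(\sigma)$.

A *state* of the pebble is a pair $(v,i)$ of a vertex and a *phase* $i\in\mathbb Z/m$. A *step* leads from $(v,i)$ to $(vw_i,i+1)$, and crosses an edge *in phase $i$*. Each state has at most one successor and one predecessor. A *run* is a sequence of consecutive steps. Runs never backtrack, since $w$ is cyclically reduced.

A *strand* is a maximal run, possibly of length zero. Either it is cyclic, or it *enters* at a free port $(v,w_{i-1}^{-1})$ and *leaves* at a free port $(v',w_{i'})$, where $(v,i)$ and $(v',i')$ are its first and last states. In a closed network, the strands correspond to the cycles of $P$.

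**Lemma 1.** *All traversals by runs of a given non-backtracking path of $m$ edges have the same direction and the same phases.*

*Proof.* The $m$ cyclic shifts of $w$ are distinct, because $w$ is not a proper power. None is a cyclic shift of $w^{-1}$, because a non-trivial element of a free group is not conjugate to its inverse. So the label of the path determines the direction and the phases. ∎

## 3 Counting Abstraction

We build networks from a few types of components, and cut the cycles of $P$ into segments at certain marked vertices. The abstraction of a network records the number of segments of each length. We show that every group element admitting the same counts is a value of $w$.

### 3.1 Components

For a generator $y$, let $J_y=\{j\mid w_j=y^{\pm1}\}$. We define two kinds of *pieces*, each inside an infinite closed network with a distinguished *central edge*. In both cases, *line $j$* is a part of the run that crosses the central edge in phase $j$. It starts at the last state of phase $0$ that is at least $3m$ steps before the crossing. It ends at the first state of phase $0$ that is at least $3m$ steps after it.

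- A *$y$-star* lies in the Cayley tree of $F$. Its central edge is a $y$-edge, and it is the union of the lines $j\in J_y$.
- A *ring* lies in the coset graph of $\langle w\rangle$, which is a circle labeled $w$ with trees attached. Its central edge is the edge $w_0$ of the circle. It is the union of the circle and the lines $j\in J_x\setminus\{0\}$.

In a ring, the run crossing the central edge in phase $0$ is a cyclic strand around the circle. By Lemma 1, each line follows the circle for fewer than $m$ edges, and then both of its halves move away into the attached trees. Thus, in either piece, a line crosses the central edge only once, and distinct lines have no common state.

Outside the central edge or the circle, the half-lines are geodesic paths of length at least $2m$, starting at the roots of trees. Any two share fewer than $m$ edges, by Lemma 1. Hence the first $m$ and last $m$ edges of each line form *private* paths: they end in a leaf, and their other vertices have degree $2$.

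We *glue* one line to another by identifying the last vertex of the former with the first vertex of the latter. The result is a network, since $w$ is cyclically reduced, and the two lines become one run. Each end of a line is glued at most once.

**Lemma 2.** *Suppose that disjoint pieces are glued so that no sequence of lines closes up. Then the only cyclic strands are those around the circles of the rings, one for each ring.*

*Proof.* A cyclic strand through a glued vertex traverses a private path. By Lemma 1 it follows the corresponding sequence of lines, which ends in a leaf, a contradiction. So a cyclic strand stays in one piece. As it does not backtrack, it winds around a circle, and Lemma 1 determines it. ∎

**Definition 1.** A *switch* consists of four $x$-stars $S_1,\dots,S_4$. Their lines $0$ are glued in this order and form the *main line*. For each $j\in J_x\setminus\{0\}$, line $j$ of $S_1$ is glued to line $j$ of $S_3$, and line $j$ of $S_2$ to line $j$ of $S_4$.

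A *control* consists of a *core*, which is an $x$-star or a ring, and one switch for each $j\in J_x\setminus\{0\}$. Line $j$ of the core is glued to the main line of the $j$-th switch. The origin of the central edge of the core is *marked*.

*Example 1.* For $w=xyx^{-1}y^{-1}$ we have $J_x=\{0,2\}$. Line $0$ crosses a central edge forwards, line $2$ crosses it backwards, and a control has a single switch. For the excluded word $x^2$, the two lines would never separate.

### 3.2 Closed Networks

A *controlled network* is a closed network with a family of pairwise disjoint subgraphs that are controls, such that each $\sigma_y$ is even and each cycle of $P$ contains a marked vertex.

**Lemma 3.** *For every large enough $n$, there is a controlled network with $n$ vertices in which some marked vertex is fixed by $P$.*

*Proof.* A *$y$-absorber* is obtained from a $y$-star as follows. At both ends of each line, glue line $0$ of the core of a fresh control whose core is a star. Then delete the central edge of the $y$-star, and call the two resulting free ports *reserved*.

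Let $M=2(m+m^2)$. Start from one control whose core is a ring, and $M+2$ absorbers for each generator. By Lemma 2, the only cyclic strand is that of the ring. It will give the marked fixed point. Call a free port *open* if it is not reserved.

At each open port, attach a tree of depth $m$ in which only the vertices of depth $m$ have free ports. Then add isolated vertices until there are $n$ vertices. Neither operation creates a cyclic strand.

For open ports $p,p'$, write $p\to p'$ if some strand enters at $p$ and leaves at $p'$. Each port has at most $m$ successors. Moreover:

$$\text{no open port satisfies } p\to p. \tag{1}$$

Indeed, such a strand has positive length, since $w$ is cyclically reduced. It would traverse the $m$ edges from a leaf to the root of an attached tree in both directions, contradicting Lemma 1.

For each $y$, there are as many open $y$-ports as open $y^{-1}$-ports. Suppose that this number $k$ exceeds $M$. Among the $k^2$ pairs of an open $y$-port and an open $y^{-1}$-port, at most $2k(m+m^2)<k^2$ are joined by a $\to$-path of length at most $2$, in either direction. Link a pair $p,p'$ that is not.

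Between consecutive crossings of the new edge, a run would follow an old strand from $\{p,p'\}$ to $\{p,p'\}$. There is none, so no cyclic strand appears. A new strand from an open port $z$ to itself would give $p\to z\to p'$ or $p'\to z\to p$ in the old network. So (1) is preserved. We repeat this until there are at most $M$ open $a$-ports for every letter $a$.

Finally, link each open port to a reserved port, and the remaining reserved ports to one another. For each $y$, at least two $y$-edges join reserved ports. Exchanging their targets changes the sign of $\sigma_y$, so we can make each $\sigma_y$ even.

Every strand, except that of the ring, uses an edge added in this last stage. It thus passes through a reserved port, and follows a half-line of an absorber to or from line $0$ of a core. Hence it visits a marked vertex in phase $0$. ∎

### 3.3 Folding

Let $\Gamma$ be a disjoint union of controlled networks. Give each of them a space as its *fibre*, all fibres having the same kind, field and type of form. Put a copy of the fibre at each vertex, and let $V_\Gamma$ be the sum of all these copies.

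The $\sigma_y$ and $P$ act on $V_\Gamma$ by permuting the copies. They belong to $G(V_\Gamma)$, since even permutations are products of commutators. Let $V_B$ be the sum of the copies at the marked vertices.

**Lemma 4.** *Let $C$ be a commutator in $I(V_B)$, extended by the identity to $V_\Gamma$. Then $CP\in w(G(V_\Gamma))$.*

*Proof.* We fold the replicas of each switch. For $j\in J_x\setminus\{0\}$ and $1\le i\le4$, take in each control the origin of the central edge of $S_i$ in the $j$-th switch. The sum $V_{j,i}$ of the fibres at these vertices has one summand per control, so we identify it with $V_B$.

Write $w_j=x^{\epsilon_j}$. Since $C^{\pm1}$ are commutators, there are $T_{j,i}\in I(V_B)$ such that

$$T_{j,3}=T_{j,1}^{-1},\qquad T_{j,4}=T_{j,2}^{-1},\qquad C^{\epsilon_j}\,T_{j,1}T_{j,2}T_{j,3}T_{j,4}=1. \tag{2}$$

Let $T$ act as $C$ on $V_B$, as $T_{j,i}$ on $V_{j,i}$, and trivially on the other fibres. An element $A\oplus A^{-1}$ is the commutator of $A\oplus1$ with the exchange of the two summands. Hence $T\in G(V_\Gamma)$. Put $\tau_x=T\sigma_x$, and $\tau_y=\sigma_y$ for $y\neq x$. It suffices to show that $w(\tau)$ is conjugate to $CP$ in $I(V_\Gamma)$.

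Consider the sum of $m$ copies of $V_\Gamma$, indexed by phases, so that there is one fibre for each state. Let $R$ and $R'$ map phase $i$ to phase $i+1$ by the value of $w_i$ under $\sigma$ and $\tau$, respectively. They differ only on the steps that cross central edges within controls. There $R'$ also applies the corresponding component of $T$, or its inverse for a backward crossing.

A *track* is one of the following families of runs, with one run in each control:

1. for a fixed $j\ne0$, the part of line $j$ of the core that begins with the crossing of the central edge, followed by the main line of the $j$-th switch;
2. for fixed $j,j'\ne0$, the glued lines $j'$ of $S_1$ and $S_3$ in the $j$-th switch;
3. the same for $S_2$ and $S_4$.

The runs of a track have the same length and phases, and cross central edges at the same positions. All these runs have pairwise disjoint sets of states. They contain every step on which $R$ and $R'$ differ, except for the steps from marked vertices in phase $0$. The latter steps share no state with a track.

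At position $t$ of a track, the fibres form a copy of $V_B$. The map $R$ sends it identically to the next copy, whereas $R'$ sends it by some $A_t\in I(V_B)$. The *footprint* of the track is the product of all the $A_t$, in order. By (2), every footprint is $1$.

Let $D$ act as $A_0\cdots A_{t-1}$ at position $t$ of each track, and trivially elsewhere. It preserves phases and is trivial at both ends of every track. Therefore $DR'D^{-1}$ agrees with $R$, except that in phase $0$ it first applies $C$. Taking $m$-th powers and restricting to phase $0$ gives $D_0\,w(\tau)\,D_0^{-1}=CP$, where $D_0\in I(V_\Gamma)$ is the restriction of $D$. ∎

### 3.4 Exactness

**Definition 2.** Let $g\in I(V)$. A *tower* of height $\ell$ with *base* $U$ is a sum $U\oplus Ug\oplus\dots\oplus Ug^{\ell-1}\subseteq V$, where $U$ is non-degenerate in kind (F). The summands are its *levels*, and the last one is its *top*.

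A *tower decomposition* of $g$ expresses $V$ as a sum of towers, such that $g$ maps the sum of the tops onto the sum of the bases. Its *counts* are the numbers of towers of each height and each isomorphism type of base.

In kinds (S) and (F), the condition on tops holds automatically, by taking complements. In all kinds, it is preserved when a tower is cut into shorter ones, or a tower of height $1$ is split into summands.

Cutting the cycles of $P$ after each marked vertex gives a tower decomposition of $P$, whose tops sum to $V_B$. Its counts form the *counting abstraction* of $\Gamma$.

**Theorem 1.** *Suppose that $\dim V_B\ge n_*$. If $g\in G(V)$ has a tower decomposition whose counts are the counting abstraction of $\Gamma$, then $g\in w(G(V))$.*

*Proof.* Match the towers of $g$ with those of $P$, identify their bases, and extend the identification level by level. This identifies $V$ with $V_\Gamma$ so that $g$ and $P$ agree on all unmarked fibres. Both map $V_B$ onto the sum of the bases.

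Thus $C=gP^{-1}\in G(V)$ preserves $V_B$ and is trivial on the other fibres. By Facts 1 and 2, it is a commutator in $I(V_B)$. Lemma 4 applies to $g=CP$. ∎

## 4 Elements with Small Eigenspaces

This section proves the following theorem.

**Theorem 2.** *Let $w\neq1$ not be a proper power. There are $\delta>0$ and $N$, depending only on $w$, such that, for every space $V$ of dimension $n\ge N$, each $g\in G(V)$ with $\nu(g)\le\delta n$ belongs to $w(G(V))$.*

We first cover almost all of $V$ by tall towers of $g$. We then cut them to match the counts of a union of replicas of two fixed networks, and apply Theorem 1.

### 4.1 Towers

**Lemma 5.** *Let $V$ be a formed space and $g\in I(V)$. Let $Z\subseteq V$ be an orthogonal sum of towers whose bases have total dimension $t$. Let $U$ be a formed space of the same type as $V$, of dimension $e\in\{1,2\}$. If*
$$\dim Z^\perp\ge L\,(4t+2\nu(g)+8),$$
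*then $Z^\perp$ contains a tower of height $L$ whose base is isometric to $U$.*

*Proof.* Put $W=Z^\perp$ and $W'=\big(\sum_{|j|<L}Zg^j\big)^\perp$. Then $W'$ has codimension at most $2Lt$ in $W$, and $W'g^j\subseteq W$ for $|j|<L$. Since $W$ is non-degenerate, $\dim(W\cap W'^\perp)\le2Lt$.

Let $f\ne0$ be a Laurent polynomial with exponents strictly between $-L$ and $L$. Then $\dim\ker f(g)\le2L\nu(g)$. Hence the subspace $\{v\in W'\mid vf(g)\perp W'\}$ has codimension in $W'$ at least

$$\dim W-4Lt-2L\nu(g)\ \ge\ 8L. \tag{3}$$

Let $\Phi$ map $(v_1,\dots,v_e)\in(W')^e$ to the list of the following values:

- $\langle v_ag^j,v_b\rangle$, for all $a,b$ and $1\le j<L$;
- $\langle v_a,v_b\rangle$, for $a<b$;
- $Q(v_a)$ in the orthogonal case, and $\langle v_a,v_a\rangle$ in the Hermitian case, for all $a$.

The Hermitian values $\langle v_a,v_a\rangle$ range over the fixed field of the involution, and all other values over $K$. So the target of $\Phi$ is an additive group $A$ with $|A|\le|K|^{4L}$. We show that $\Phi$ is onto.

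Let $p$ be the characteristic, $\mathrm{Tr}$ the trace of $K$ over $\mathbb F_p$, and $\lambda:A\to\mathbb F_p$ a non-zero additive map. On each coordinate, $\lambda$ is multiplication by a coefficient followed by the trace to $\mathbb F_p$. The polarization of $\lambda\circ\Phi$ is therefore

$$\beta(v,v')=\mathrm{Tr}\sum_{a,b}\langle v_af_{ab}(g),v'_b\rangle,$$

where the $f_{ab}$ are Laurent polynomials with exponents strictly between $-L$ and $L$. The coefficients of $\lambda$ on the three kinds of coordinates appear, respectively, in degree $j$ of $f_{ab}$, in degree $0$ of $f_{ab}$, and in degree $0$ of $f_{aa}$. So some $f_{ab}$ is non-zero.

Apply (3) to this $f_{ab}$ and to the tuples whose only non-zero entry is $v_a$. It shows that the radical of $\beta$ has index at least $|K|^{8L}$. Expanding the square gives

$$\Big|\mathbb E_v\,\exp\big(2\pi i\,\lambda(\Phi(v))/p\big)\Big|^2\le\Pr_v\,[v\in\operatorname{rad}\beta]\le|K|^{-8L}.$$

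There are fewer than $|K|^{4L}$ non-zero maps $\lambda$, and each has Fourier coefficient of modulus at most $|K|^{-4L}$. By Fourier inversion, $\Phi$ takes every value.

Prescribe $0$ on the first kind of coordinates, and the values of a basis of $U$ on the others. A solution spans the base of the required tower. ∎

**Lemma 6.** *Fix an integer $H\ge1$, a real $\eta\in(0,1)$ and a finite list $\Lambda$ of positive integers. There are $\delta>0$ and $N$ such that, if $n=\dim V\ge N$, every $g\in I(V)$ with $\nu(g)\le\delta n$ has a tower decomposition consisting of:*

1. *towers of height $H$ whose bases are standard fibres;*
2. *at most one further tower of height $1$, of dimension at most $\eta n$;*
3. *if $V$ is formed with anisotropic part $U_0\ne0$, one tower with base isometric to $U_0$ for each height in $\Lambda$.*

*Proof.* *Kind (S).* Cut each cycle into segments of length $H$. Fewer than $H$ points per cycle remain, so $\delta=\eta/H$ works.

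*Kind (L).* The space is a sum of $\nu(g)$ cyclic modules $K[z]/(f)$, with $f$ monic. For one of them, write $\deg f=\ell+sH$, where $\ell<2H$, and $\ell\ge H$ if $s>0$. Let $W$ be the space of polynomials of degree less than $\ell$. For $0\le i\le s$, let $f_i$ be the quotient in the division of $f$ by $z^{(s-i)H}$. It has degree $\ell+iH$.

By comparing degrees, the module is the sum of $W$ and the towers spanned by $f_i,zf_i,\dots,z^{H-1}f_i$, for $i<s$. We have $zW\subseteq W+Kf_0$ and $z^Hf_i\in f_{i+1}+W$, and $f_s=0$ in the module. So the condition on tops holds, with $W$ as a tower of height $1$. The spaces $W$ have total dimension at most $2H\nu(g)$, so $\delta=\eta/(2H)$ works.

*Kind (F).* We add towers one at a time by Lemma 5, keeping its notation. If $\delta$ is small and $n$ is large, we can first add the towers of item 3.

Let $s=\lceil40/\eta\rceil$ and $L_i=2^{s-i}H$, and assume $\delta\le\eta/(8L_1)$. In stage $i=1,\dots,s$, add $\lfloor\eta n/(64L_i)\rfloor$ towers of height $L_i$ based on hyperbolic planes. Stop as soon as $\dim Z^\perp\le\eta n$.

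During stage $i$, summing a geometric series gives $t\le\eta n/(16L_i)+O(1)$. Hence, for large $n$,

$$L_i(4t+2\nu(g)+8)\le\eta n/4+\eta n/4+O(1)\le\eta n,$$

so Lemma 5 applies until we stop. A completed stage covers dimension at least $\eta n/32-2L_1\ge\eta n/40$. Since $s$ completed stages would cover dimension $n$, we do stop. Finally, cut the towers added in these stages into towers of height $H$, and take $Z^\perp$ for item 2. ∎

### 4.2 Matching the Counts

*Proof of Theorem 2.* By Lemma 3, fix controlled networks $Y$ and $Y'$ with $n_0\equiv1\pmod 4$ and $h=n_0+1$ vertices. Each has a tower of height $1$, and all their towers have height at most $h$.

Let $U_0$ be the anisotropic part of $V$, omitted in kinds (S) and (L). By Fact 3, for large $n$ the space $V$ is the sum of $U_0^{\oplus n_0}$ and $k$ standard fibres, with $n\le3k$. Since $n_0$ and $h$ are coprime, $k=an_0+bh$ for some integers $a,b\ge0$.

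Let $\Gamma$ consist of $a$ replicas of $Y$ and $b$ replicas of $Y'$ with standard fibres. If $U_0\ne0$, add one replica of $Y$ with fibre $U_0$. At least $k/h$ towers of $\Gamma$ have a standard base and height $1$. In particular, $\dim V_B\ge n_*$ for large $n$. The other towers with a standard base have at most $k(1-1/h)$ levels in total.

Apply Lemma 6 with $H=2h^2$, $\eta=1/(6h)$, and $\Lambda$ the list of heights of the towers of $Y$. Item 3 matches the replica with fibre $U_0$. The towers of item 1 have at least $k-\eta n\ge k(1-\frac1{2h})$ levels.

For each tower of $\Gamma$ with a standard base and height at least $2$, cut a tower of the same height from the bottom of what remains of some tower of item 1. If this ever became impossible, each tower of item 1 would have fewer than $h$ levels left. We would already have used more than

$$k\Big(1-\frac1{2h}\Big)\Big(1-\frac hH\Big)\ge k\Big(1-\frac1h\Big)$$

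levels, a contradiction.

Make each unused level a tower of height $1$. Split the tower of item 2 into standard fibres, which is possible in kind (F) by Witt cancellation. By comparing dimensions, the number of towers of height $1$ is now also the same as in $\Gamma$. Theorem 1 gives $g\in w(G(V))$. ∎

## 5 Images of Word Maps

For permutations, short cycles can be treated separately, and one long cycle suffices.

**Theorem 3.** *Let $w\ne1$ not be a proper power. There is $L$ such that, for all $n$, every element of $A_n$ with a cycle of length at least $L$ belongs to $w(A_n)$. In particular, every element outside $w(A_n)$ has order dividing $L!$.*

*Proof.* Let $(\gamma_i)$ be the lower central series of $F$, and let $w\in\gamma_i\setminus\gamma_{i+1}$. Then $w$ is central of infinite order in $F/\gamma_{i+1}$. For each $\ell\ge1$, the quotient of this group by $\langle w^\ell\rangle$ is finitely generated and nilpotent, hence residually finite. So $w$ has order exactly $\ell$ in some finite quotient of $F$.

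On two copies of the regular action of this quotient, all generators are even. Thus, for some $b_\ell\ge1$, a permutation consisting of exactly $b_\ell$ cycles of length $\ell$ is a value of $w$ in the corresponding alternating group.

Take $\delta,N$ from Theorem 2. Put $b=\sum_{\ell<2/\delta}b_\ell$ and $L=\lceil\max(N,2b/\delta)\rceil$, and let $g\in A_n$ have a cycle of length at least $L$. For each $\ell<2/\delta$, remove from $g$ as many blocks of $b_\ell$ cycles of length $\ell$ as possible.

What remains is an even permutation of $n'\ge L$ points with at most $b+\delta n'/2\le\delta n'$ cycles. It is a value of $w$ by Theorem 2. The disjoint union of these solutions has value $g$. ∎

Next we count the elements to which Theorem 2 does not apply.

**Lemma 7.** *For each $\delta\in(0,1)$ there are $c>0$ and $N$ such that, if $V$ is finite of dimension $n\ge N$, the proportion of $g\in G(V)$ with $\nu(g)>\delta n$ is at most $|G(V)|^{-c}$.*

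*Proof.* The mean of $n^{\nu(g)}$ over $S_n$ is $\binom{2n-1}{n}\le4^n$. So the proportion in $A_n$ is at most $2\cdot4^nn^{-\delta n}$, which suffices.

In the other kinds, $\nu(g)>\delta n$ implies $\dim\ker f(g)>\delta n$ for some monic irreducible $f$ of degree $e\le1/\delta$. Fix $f$, and let $k=\lfloor\delta^3n/2\rfloor$. Call a linearly independent tuple $(u_{i,j})_{1\le i\le k,\,0\le j<e}$ *adapted* to $g$ if $u_{i,j}=u_{i,0}g^j$ and $u_{i,0}f(g)=0$ for all $i,j$.

If $\dim\ker f(g)>\delta n$, there are at least $|K|^{(\delta n-1)k}$ adapted tuples. Indeed, we can choose each $u_{i,0}$ in the kernel, outside the span of the earlier vectors. Independence follows from the irreducibility of $f$.

Now let $g$ be uniform in $I(V)$. A given tuple is adapted only if $g$ maps it to one specific tuple, determined by it and by $f$. This has probability at most the inverse of the size of its orbit. So the expected number of adapted tuples is at most the number of orbits on independent $ek$-tuples. There is one orbit in kind (L). In kind (F), Witt's theorem bounds their number by $|K|^{(ek)^2}\le|K|^{\delta nk/2}$.

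By Markov's inequality, $\dim\ker f(g)>\delta n$ has probability at most $|K|^{-k(\delta n/2-1)}$. There are at most $|K|^{1+1/\delta}$ choices of $f$, and $G(V)$ has index at most $|K|^2$ in $I(V)$. The proportion is thus at most $|K|^{-cn^2}$ for some $c>0$ and all large $n$, whereas $|G(V)|\le|K|^{n^2}$. ∎

Below, $G$ is a finite simple group, either alternating of degree $r$ or of Lie type of rank $r$. Every word $w\ne1$ can be written as $u^d$, where $d\ge1$ and $u$ is not a proper power.

**Theorem 4.** *Let $w=u^d$ as above. There are $c>0$ and $N$ such that, if $r\ge N$, then $w(G)$ consists of all $d$-th powers in $G$, with at most $|G|^{1-c}$ exceptions.*

*Proof.* Apply Theorem 2 and Lemma 7 to $u$, and pass from $G(V)$ to its simple quotient. This gives $|G\setminus u(G)|\le|G|^{1-c}$. The set $w(G)$ is the image of $u(G)$ under $g\mapsto g^d$. ∎

For the size conjecture we use two known bounds, valid for every $w\ne1$. For groups of Lie type of rank at most $r_0$, we have $|w(G)|\ge c(w,r_0)|G|$ [7]. For groups of Lie type that are neither linear nor unitary, we have $|w(G)|\ge c(w)|G|/r$ [8].

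**Theorem 5.** *For every word $w\ne1$ there is $c>0$ such that $|w(G)|\ge c|G|/r$ for all $G$.*

*Proof.* By the bounds just quoted, we may assume that $r$ is large and that $G$ is alternating, linear or unitary. The relative error in Theorem 4 is $o(1/r)$. So it suffices to show that the $d$-th powers have density at least $c(d)/r$.

For $A_n$, choose $t\in\{2,3\}$ with $t\equiv n\pmod2$. By the Chinese remainder theorem, $n$ is a sum of $t$ units modulo $2d$. Hence there are at least $c'(d)n^{t-1}$ partitions of $n$ into $t$ parts coprime to $2d$. Each gives a class of density at least $1/(t!\,n^t)$ in $S_n$. Its elements have order coprime to $2d$, so they are even and are $d$-th powers of their own powers.

For $\mathrm{SL}_n(q)$ and $\mathrm{SU}_n(q)$, put $\epsilon=1$ and $\epsilon=-1$, respectively. There is a cyclic maximal torus $T$ of order $(q^n-\epsilon^n)/(q-\epsilon)\ge q^{n-2}$. Its elements are indexed by scalars $\lambda$, and have eigenvalues $\lambda^{(\epsilon q)^i}$ for $0\le i<n$. At most $\sum_{1\le j\le n/2}(q^j+1)\le3q^{n/2}$ of them have a repeated eigenvalue. Each of the others has centralizer $T$, and is conjugate to at most $n$ elements of $T$. So the $d$-th powers have density at least

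$$\frac{|T|/d-3q^{n/2}}{n|T|}\ge\frac1{2dn}$$

for large $n$. This density does not decrease in the simple quotient. ∎

## 6 Conclusions

Folding the replicas of a fixed set of components reduces the equation $w=g$ to finding a tower decomposition of $g$ with prescribed counts. This proves the size conjecture, and shows that non-power words are almost surjective on all finite simple groups of large rank. The surjectivity conjecture itself is not settled here. What remains of it concerns permutations of bounded order, and elements of classical groups with an eigenspace of dimension proportional to the rank.
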